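# A Near-Linear Time Approximation Scheme for Quotient Vertex-Cuts in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The **minimum quotient vertex-cut** problem asks, given a graph with costs and weights on its vertices, for the vertex set that is cheapest relative to the weight it cuts off. In planar graphs, the edge version reduces to shortest paths in a lifted graph. This reduction fails for vertex-cuts, whose boundary may visit a vertex many times while paying for it once. The best known approximation ratios for planar graphs date from 2003, and approach $7/3$ in general and $4/3$ for unweighted graphs.

We give a deterministic $(1+\varepsilon)$-approximation for arbitrary costs and weights. For every fixed $\varepsilon>0$, it runs in near-linear time. The same bounds hold for the vertex expansion of an unweighted planar graph. Our algorithm extends the divide and conquer over nets that Lynch and Spalding-Jamieson used to separate two points in the plane.

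## 1 Introduction

A **vertex-cut** of a graph $G=(V,E)$ is a partition $(A,B,C)$ of $V$, with parts allowed to be empty, such that no edge joins $A$ to $B$. Given vertex costs $c$ and vertex weights $w$, its **quotient** is
$$\frac{c(C)}{\min\{w(A),w(B)\}+w(C)},$$
or $\infty$ if the denominator is zero. The **minimum quotient vertex-cut problem** asks for a vertex-cut attaining the smallest quotient, which we denote $\mathrm{OPT}$. For example, in a large unweighted $K_{2,n}$, the best cut removes the two hubs and divides the other vertices evenly.

Quotient cuts identify bottlenecks. In a road network, they describe the junctions whose closure strands the most people per junction closed. They are also the standard subroutine for finding balanced separators [4, 6], which drive many divide and conquer algorithms.

The edge version of the problem is well understood in planar graphs. Park and Phillips [9] showed that it is weakly NP-hard, and solved it in pseudo-polynomial time. They search for a closed walk in the dual graph, lifted so that each state records the weight enclosed so far. Abboud, Cohen-Addad and Klein [1] gave a constant-factor approximation in near-linear time.

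The vertex version contains the edge version, by subdividing edges, and much less is known about it. Amir, Krauthgamer and Rao [2] obtained ratio $1+\frac43(1+\varepsilon)$ in planar graphs in $O(Wn^{3+2/\varepsilon})$ time, where $n=|V|$ and $W$ is the total weight. Their ratio improves to $\frac43(1+\varepsilon+o(1))$ if an optimal separator has negligible weight, as in unweighted graphs. It reaches $1+\varepsilon+o(1)$ under the further promise that one side of that cut weighs at most $W/3$. Feige, Hajiaghayi and Lee [4] obtained a constant ratio for graphs excluding a fixed minor, and $O(\sqrt{\log n})$ in general. See [5] for recent fast algorithms in general graphs. To our knowledge, it has remained open whether planar graphs admit a polynomial-time approximation scheme, even without costs or weights.

We start from an idea that Lynch and Spalding-Jamieson [8] used for a geometric problem. A smallest set of objects separating two points is a shortest path in a lifted space, from an unknown source [11]. To avoid trying every source, they cut the instance recursively along paths, as in Reif's algorithm [10], and replace each path by a sparse *net*. The optimum may cross these paths many times, but it pays for a detour only at the *first* path of the recursion that it meets. We show that this principle extends from one closed curve to the branching systems of curves that describe vertex-cuts.

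### 1.1 Our Results

We give an approximation scheme that runs in near-linear time. Costs are integers in $[1,U]$ and weights are integers in $[0,U]$, not all zero. Our bounds are listed in Table 1, and the theorems are stated in Section 6.2.

| Planar input | Best known ratio [2] | Our ratio | Our running time |
|---|---|---|---|
| Costs and weights | $1+\frac43(1+\varepsilon)$ | $1+\varepsilon$ | $n\log^2(nU)\,(\varepsilon^{-1}\log n)^{O(\varepsilon^{-4})}$ |
| Unweighted | $\frac43(1+\varepsilon+o(1))$ | $1+\varepsilon$ | $n\,(\varepsilon^{-1}\log n)^{O(\varepsilon^{-4})}$ |

**Table 1.** Approximation algorithms for minimum quotient vertex-cut. Ours are deterministic. The earlier ones take $O(Wn^{3+2/\varepsilon})$ time.

The proof has five components:

- In Section 2, we encode vertex-cuts as *diagrams*. These are assembled from constant-size parts, and have an additive length and an additive *voltage* that records enclosed weight.
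- In Section 3, we show that some near-optimal diagram is *narrow*: any two disjoint connected parts of it are joined by $O(\varepsilon^{-2})$ edges.
- In Section 4, we build separating paths and nets at every distance scale.
- In Section 5, we show that interchangeable parts of a diagram have similar voltages on average. This lets us store few of them.
- In Section 6, we assemble a narrow diagram by divide and conquer, joining parts only at nets.

We do not obtain a polynomial dependence on $1/\varepsilon$, and we do not settle the exact complexity of the unweighted problem.

## 2 Reduction to Diagrams

In this section, we replace vertex-cuts by objects that can be added together without checking whether they cross.

**Simplifying assumptions.** If two components of $G$ have positive weight, then $\mathrm{OPT}=0$. Otherwise we discard the weightless components. We therefore assume that $G$ is simple, connected and embedded in the sphere, with $n\ge2$. We also assume $0<\varepsilon\le1$ and, by Appendix A, $U\le(n/\varepsilon)^{O(1)}$.

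Scale the weights to sum to $1$, so that $1\le\mathrm{OPT}\le nU$. We write $\mathbb E$ and $\Pr$ for a vertex drawn according to $w$, and $\|x\|$ for the distance from $x$ to the nearest integer.

Fix a target $q>0$. We look for a vertex-cut of quotient less than $q$. If some vertex has $c(v)<q\,w(v)$, then $(\emptyset,V\setminus\{v\},\{v\})$ is such a cut, so assume there is no such vertex. The **length** of $v$ is $\ell(v)=c(v)-q\,w(v)/2$. It satisfies
$$\ell(v)\ge c(v)/2\ge 1/2\qquad\text{and}\qquad w(v)/2\le \ell(v)/q. \tag{1}$$
Since $\|w(A)+w(C)/2\|=\min\{w(A),w(B)\}+w(C)/2$, a vertex-cut has quotient less than $q$ exactly when
$$\ell(C)<q\,\|w(A)+w(C)/2\|. \tag{2}$$

**Corners and voltages.** List the edges at a vertex $v$ clockwise as $e_0,\dots,e_{d-1}$, and put $e_d=e_0$. For $1\le i\le d$, the **corner** $(v,i)$ lies between $e_{i-1}$ and $e_i$, in a face $f(v,i)$. The **radial graph** $R$ has a node for each vertex and each face of $G$, and an edge from $v$ to $f(v,i)$ for each corner. Its faces correspond to the edges of $G$.

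A **labelling** is a function $\alpha:E\to\mathbb Z$. It defines a flow $z_\alpha(v,i)=\alpha(e_i)-\alpha(e_{i-1})$ on $R$. By planar duality, these flows are exactly the integer circulations of $R$, and $z_\alpha$ determines $\alpha$ up to a constant. Write $\bar\alpha(v)=\alpha(e_0)$.

Following Park and Phillips [9], we compute numbers $g(v,i)$ such that every labelling satisfies
$$\sum_{(v,i)}g(v,i)\,z_\alpha(v,i)\equiv\mathbb E\,\bar\alpha\pmod 1. \tag{3}$$
To do so, take a spanning tree of the dual of $R$, with root $o$. Each difference $\alpha(e)-\alpha(o)$ is a signed sum of $z_\alpha$ along a tree path. Hence $\mathbb E\,\bar\alpha-\alpha(o)$ is a linear function of $z_\alpha$. Its coefficients are signed subtree weights, and we take them as $g$.

**Fragments and diagrams.** A **token** is either a face of $G$, or a tuple $(v,i,s,j)$ consisting of a corner, a sign $s\in\{-1,1\}$ and a level $j\in\{0,1\}$. An **atom** consumes and produces tokens. For each corner $(v,i)$, sign $s$ and level $j$, we have the following atoms, where $\Delta=s(1-2j)$.

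| Atom | Consumes | Produces | Length | Voltage |
|---|---|---|---|---|
| open | nothing | $(v,i,s,0)$ | $\ell(v)$ | $s\,w(v)/2$ |
| close | $(v,i,s,0)$ | nothing | $0$ | $0$ |
| step, if $i<\deg v$ | $(v,i,s,j)$ | $(v,i+1,s,j)$ | $0$ | $0$ |
| switch | $(v,i,s,j)$ | $(v,i,s,1-j)$ and $\Delta$ copies of $f(v,i)$ | $0$ | $\Delta\,g(v,i)$ |

Producing $-1$ copies means consuming one. A switch carries flow $\Delta$ on its corner, and the other atoms carry no flow. There are $O(n)$ atoms.

A **fragment** $F$ is a multiset of atoms. Its length $\ell(F)$, voltage $x(F)\in\mathbb R/\mathbb Z$ and flow are the sums over its atoms. Its **boundary** $\partial F$ is the integer vector of tokens produced minus tokens consumed. A **diagram** is a fragment with zero boundary.

A **rail** at $v$ consists of an open atom, some steps and switches, and a close atom, each consuming the tuple produced by its predecessor. We allow at most one switch per corner. A rail with two switches represents a curve passing through $v$. A rail with more switches represents several passes, which pay $\ell(v)$ only once.

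The next lemma rounds diagrams by the usual level-set argument.

**Lemma 1.** *The flow of a diagram $Z$ equals $z_\alpha$ for some labelling $\alpha$. Moreover:*

*(a) If $\ell(Z)<q\|x(Z)\|$, then a vertex-cut of quotient less than $q$ can be found with $O(n\log n)$ arithmetic operations, given the multiplicities of the open and switch atoms of $Z$.*

*(b) $\mathbb E\,|\bar\alpha-\mathbb E\,\bar\alpha|\le4\ell(Z)/\mathrm{OPT}$.*

*Proof.* Let $n_v^s$ count the open atoms of sign $s$ at $v$. Since tokens are conserved, at most $n_v^s$ steps of sign $s$ lead from corner $i$ to corner $i+1$. The total flow on corners $1,\dots,i$ equals the number of these steps with level $1$ and sign $+1$, minus the number with level $1$ and sign $-1$. It therefore lies in $[-n_v^{-1},n_v^{1}]$, and is zero for $i=\deg v$. Flow is also conserved at the faces. Hence the flow is some $z_\alpha$, and every edge at $v$ has its label in
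$$I_v=[\bar\alpha(v)-n_v^{-1},\ \bar\alpha(v)+n_v^{1}].$$

In particular, adjacent vertices have intersecting intervals. For $t\in\mathbb Z+\frac12$, let $A_t$, $B_t$ and $C_t$ be the vertices whose intervals lie above $t$, lie below $t$, and contain $t$. This is a vertex-cut. Summing over the values $t$ between the extreme interval endpoints, and using (3), gives
$$\sum_t\ell(C_t)=\ell(Z),\qquad\sum_t\Big(w(A_t)+\tfrac12w(C_t)\Big)\equiv\sum_v w(v)\,\mathrm{midpoint}(I_v)\equiv x(Z).$$
Under the hypothesis of (a), the triangle inequality for $\|\cdot\|$ shows that some $t$ satisfies (2). We find it by sweeping the sorted endpoints.

For (b), the expected distance from $\bar\alpha$ to its median is
$$\sum_t\min\{\Pr[\bar\alpha>t],\Pr[\bar\alpha<t]\}\le\sum_t\big(\min\{w(A_t),w(B_t)\}+w(C_t)\big)\le\sum_t\frac{c(C_t)}{\mathrm{OPT}}.$$
By (1), this is at most $2\ell(Z)/\mathrm{OPT}$. Replacing the median by the mean at most doubles it. ∎

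## 3 Narrow Diagrams

In this section, we show that it suffices to search for diagrams of a restricted shape.

A **wired diagram** is a nonempty diagram made of at most one rail per vertex, together with a pairing of each produced face token with a consumed copy. We view it as a graph of maximum degree three on its $O(n)$ atoms. Each edge carries one token from its producer to its consumer. A wired diagram is **$\beta$-narrow** if it is connected, and any two disjoint connected sets of atoms are joined by at most $\beta$ edges.

Throughout, let
$$k=\lceil8/\varepsilon\rceil,\qquad m=\lceil20/\varepsilon\rceil,\qquad\beta=(3k+2)(4m+1)=O(\varepsilon^{-2}).$$

**Proposition 2.** *If $q\ge(1+\varepsilon)\mathrm{OPT}$, then some $\beta$-narrow wired diagram $Z$ satisfies $q\|x(Z)\|\ge(1+\varepsilon/4)\ell(Z)$.*

Amir, Krauthgamer and Rao [2] use cuts arranged as trees of bounded depth. Step 4 below also bounds a depth, by Baker's shifting technique [3]. We additionally allow $O(1/\varepsilon)$ independent cycles, and Step 2 shows that these suffice to preserve balance.

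*Proof.* **Step 1: Colouring the edges.** A labelling $\alpha:E\to\{0,1\}$ defines a vertex-cut. Its separator $C_\alpha$ consists of the vertices that see both labels, and $A_\alpha$ consists of those that see only $1$. Put $x(\alpha)=w(A_\alpha)+w(C_\alpha)/2$.

Let $(A,B,C)$ be optimal. Then $C\ne\emptyset$ and
$$q\|w(A)+w(C)/2\|\ge(1+\varepsilon)c(C)-q\,w(C)/2\ge(1+\varepsilon)\ell(C).$$
Label the edges touching $A$ with $1$, and all others with $0$. Then $C_\alpha\subseteq C$. Each $v\in C\setminus C_\alpha$ changes the quantity inside the norm by $w(v)/2\le\ell(v)/q$. Hence $\|x(\alpha)\|>0$ and $q\|x(\alpha)\|\ge(1+\varepsilon)\ell(C_\alpha)$.

**Step 2: Merging regions.** Let $\Gamma$ be the subgraph of $R$ formed by the corners with $z_\alpha\ne0$. We call its faces *regions*. All edges of $G$ corresponding to one region have the same label. Flipping that label merges the region with its neighbours, and adds no vertex to $C_\alpha$.

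Flipping a $0$-region changes the contribution of $v$ to $x(\alpha)$ only if the region holds all the $0$-edges of $v$. So if there are more than $k$ such regions, one of them can be flipped to raise $x(\alpha)$ by an amount in $[0,1/k]$. The symmetric statement holds for $1$-regions.

While both labels have more than $k$ regions, flip such a $0$-region if $x(\alpha)\le1/2$, and such a $1$-region otherwise. The number of regions drops each time. A flip can decrease $\|x(\alpha)\|$ only by crossing $1/2$, and then it leaves $\|x(\alpha)\|\ge1/2-1/k$. Thus $\|x(\alpha)\|$ retains at least a $1-2/k$ fraction of its initial value. Exchanging the two labels if necessary, we end with at most $k$ regions labelled $0$, and
$$q\|x(\alpha)\|\ge(1+\varepsilon/2)\ell(C_\alpha)>0.$$

**Step 3: Curves.** Call the boundary walks of the $1$-regions *curves*. They use each edge of $\Gamma$ once. Consider the bipartite multigraph that joins each curve to the nodes of $\Gamma$ it visits, with one edge per visit. It has $|E(\Gamma)|$ edges, and the same number $\kappa$ of components as $\Gamma$. If there are $r$ curves, Euler's formula shows that its cycle space has dimension
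$$|E(\Gamma)|-|V(\Gamma)|-r+\kappa=(\text{number of regions})-1-r\le k.$$
Here we used that every $1$-region contributes a curve. Let $I$ be the subgraph on the curves and the vertices of $C_\alpha$. Any spanning forest of $I$ omits at most $k$ edges.

Each visit of a curve to a vertex $v$ bounds a *wedge* of $1$-edges. Different wedges at $v$ are disjoint, and their corners alternate between flow $+1$ and flow $-1$. Hence every nonempty set $\mathcal C$ of curves defines a wired diagram $Z(\mathcal C)$, as follows. At each visited vertex, use one rail that switches at the corners used by $\mathcal C$. Its sign is the flow on the first of these corners. Pair the face tokens along the curves.

If $\mathcal C$ contains all curves, then $\ell(Z(\mathcal C))=\ell(C_\alpha)$. Each rail then has a sign $s$ with $\bar\alpha(v)+s/2=1/2$, so (3) gives $x(Z(\mathcal C))\equiv x(\alpha)$.

**Step 4: Shifting.** Run breadth-first search from a curve in each component of $I$. Say that a curve at distance $2j$ lies in layer $j$. Each vertex is visited from at most two layers, and these are consecutive. Divide the layers into blocks of $m$. For one of the $m$ offsets, the vertices visited from two blocks have total length at most $\ell(C_\alpha)/m$.

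Split each block into groups of curves connected through shared vertices, and call the groups $\mathcal C_1,\mathcal C_2,\dots$. A vertex visited from two blocks now has two rails instead of one. This adds $\ell(v)$ to the total length, and changes the total voltage by at most $3w(v)/2\le3\ell(v)/q$. Therefore
$$\sum_j\ell(Z(\mathcal C_j))\le\Big(1+\frac1m\Big)\ell(C_\alpha),\qquad q\sum_j\|x(Z(\mathcal C_j))\|\ge\Big(1+\frac\varepsilon2-\frac3m\Big)\ell(C_\alpha).$$
By the choice of $m$, some $Z=Z(\mathcal C_j)$ has $q\|x(Z)\|\ge(1+\varepsilon/4)\ell(Z)$.

Let $I'$ be the connected subgraph of $I$ on this group and its vertices. It has at most $k$ edges outside the search forest, and every forest path in it has at most $4m$ edges.

**Step 5: Narrowness.** The graph $Z$ is connected because $I'$ is. Add an edge between the two ends of each rail, and call the result $Z^+$. Draw each closed rail as a small circle around its vertex. Draw the face edges along the curves, pushed slightly into the $1$-regions. This is a plane drawing. Each circle bounds a face. So does each curve, when routed along the arcs of its wedges. In the dual of $Z^+$, these faces induce $I'$, once we suppress the degree-two nodes of $Z^+$.

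If $I'$ has $t$ edges, then $Z^+$ has $2t$ nodes of degree three, and so it has $t+2$ faces. Since $I'$ has at least $t+1-k$ nodes, there are at most $k+1$ other faces. A simple dual cycle thus uses at most $2(k+1)+k$ edges outside the search forest, and has at most $(3k+2)(4m+1)=\beta$ edges in total.

Finally, any two disjoint connected sets extend to a partition of $Z^+$ into two connected sets. The edges across that partition form a simple dual cycle. ∎

## 4 Nets on Separating Paths

In this section, we assign to each atom a short list of tokens at which fragments may be joined. Nets on shortest-path separators are a standard tool in planar distance oracles [13], and a related device is used for edge cuts in [1]. Here, a cheap fragment may use part of an expensive rail without paying for it. We therefore use a different metric at each scale.

Let $p=3\beta+3$, and let $\gamma\in(0,1/2]$ be a parameter fixed later. A **scale** is a power of two in $[1/n,2nU]$.

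**Heights.** For a scale $\sigma$, give each edge of $R$ at $v$ the length $\min\{\ell(v),\sigma\}/2$. Compute a shortest-path tree rooted at a face. The **height** of a node is its distance from the root. A token $(v,i,s,j)$ has the height of $v$.

**Bags.** Form a planar graph $H$ from $R$ by subdividing each edge with a node for its corner, and joining $(v,i)$ to $(v,i+1)$ for $i<\deg v$. Every token is located at a face or a corner of $H$. The tokens of one atom occupy a single node or two adjacent nodes. Extend the shortest-path tree to $H$ by attaching each unused corner to its vertex.

We use the following form of the Lipton–Tarjan theorem [7, 13]. Given a node-weighted planar graph with a rooted spanning tree, one can find in linear time three root paths whose removal leaves components of at most half the total weight.

Apply this to $H$ with unit weights, and recurse on each component, contracting the nodes already removed into a root of weight zero. Call the nodes removed in one call a **bag**. In $O(n\log n)$ time we obtain a rooted tree of bags, of depth $O(\log n)$, with two properties:

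- Each bag lies on three root paths of the spanning tree.
- Every connected subgraph of $H$ meets a unique shallowest bag, which is an ancestor of all bags that it meets.

A bag counts as its own ancestor. The bag of a token is the bag of its location.

**Snapping.** Divide the heights into intervals $[a\gamma\sigma,(a+1)\gamma\sigma)$ for integers $a$. For a face $f$, let $\rho_\sigma(f)$ be the face nearest the root, among those on the root path of $f$ with height in the same interval as $f$. For a token $\tau=(v,i,s,j)$, define
$$\rho_\sigma(\tau)=\begin{cases}\tau&\text{if }\ell(v)>\gamma\sigma,\\-sj\cdot\rho_\sigma(f(v,i))&\text{otherwise.}\end{cases}$$
Thus $\rho_\sigma(\tau)$ is zero or a signed token, whose height is within $\sigma$ of that of $\tau$. Extend $\rho_\sigma$ linearly.

**Lemma 3.** *For every token $\tau$ and scale $\sigma$, there are two fragments with boundaries $\pm(\rho_\sigma(\tau)-\tau)$, opposite flows, and lengths at most $2\gamma\sigma$.*

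*Proof.* If $\rho_\sigma(\tau)=\tau$, take empty fragments.

For a face $f$, the tree path to $\rho_\sigma(f)$ has length less than $\gamma\sigma$, so none of its edge lengths were capped. At each vertex on it, take a rail that switches at the two corners of the path. Such a rail moves one face token across the vertex, in a direction determined by its sign. The two directions give the two fragments.

Now let $\tau=(v,i,s,j)$ with $\ell(v)\le\gamma\sigma$. If $j=0$, use a close atom for one fragment and an open atom for the other. If $j=1$, a switch followed by a close atom has boundary $-\tau-sf(v,i)$. An open atom followed by a switch has the opposite boundary and flow. Add to each the appropriate fragment for the face $f(v,i)$. ∎

We call these fragments **connectors**. We never need to store steps, and a nonempty face connector is one rail plus another face connector. So all connectors of one scale, with their lengths and voltages, can be represented in $O(n)$ time and space.

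**Nets.** The **net** of a bag is the set of tokens occurring in $\rho_\sigma(\tau)$, over all tokens $\tau$ in the bag. For an atom $y$, let $\Pi(y)$ contain:

- the tokens of $y$; and
- for each scale $\sigma$ and each token $\tau'$ of $y$, every token that lies in the net of an ancestor of the bag of $\tau'$ and has height within $(p+2)\sigma$ of $\tau'$.

**Lemma 4.** *Each set $\Pi(y)$ has size $O(\beta\gamma^{-1}\log^2(nU))$, and all of them can be computed in $n(\beta\gamma^{-1}\log(nU))^{O(1)}$ time.*

*Proof.* Fix a scale and a root path. Its faces contribute at most one net token per height interval. Its corners at vertices with $\ell(v)\le\gamma\sigma$ snap to the same tokens, except possibly the last corner. The remaining vertices are more than $\gamma\sigma$ apart in height, and each has at most two corners on the path. So the path contributes $O(\beta/\gamma)$ tokens to any window of $O(p\sigma)$ heights.

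There are three paths per bag, $O(\log n)$ ancestors and $O(\log(nU))$ scales. To compute the sets, sort each net by height and use binary search. ∎

## 5 The Spread of Voltages

In this short section, we compare fragments with equal boundaries. Two such fragments may both be very cheap and still have very different voltages, because they share an expensive rail. However, this cannot happen in many parts of one diagram at once.

**Lemma 5.** *Assume $q\ge\mathrm{OPT}$. Let $Z=F_0+F_1+\dots+F_r$ be a diagram, and let $F'_1,\dots,F'_r$ be fragments with $\partial F'_i=\partial F_i$. Put $M=(\ell(Z)+\sum_i\ell(F'_i))/\mathrm{OPT}$. Then*
$$\sum_{i=1}^r\|x(F'_i)-x(F_i)\|=O(M+M^2).$$

*Proof.* Replacing any subset of the $F_i$ by the corresponding $F'_i$ gives a diagram of length at most $M\cdot\mathrm{OPT}$. In particular, the flows of $F'_i$ and $F_i$ differ by $z_{\alpha_i}$ for some labelling $\alpha_i$. Put $b_i=\bar\alpha_i$ and $\mu_i=\mathbb E\,b_i$, and shift $\alpha_i$ by an integer so that $|\mu_i|\le1/2$.

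By (3), the difference $x(F'_i)-x(F_i)$ is $\mu_i$ plus the contribution of open atoms. By (1), these contributions have total absolute value at most $M$. It remains to bound $S=\sum_i|\mu_i|$.

Let $\xi_1,\dots,\xi_r\in\{-1,1\}$. Apply Lemma 1(b) to the diagram with replacements where $\xi_i=1$, and to the one with replacements where $\xi_i=-1$. Subtracting their labellings gives
$$\mathbb E\,\Big|\sum_i\xi_i(b_i-\mu_i)\Big|\le8M. \tag{4}$$

Suppose $S>32M$, and choose signs with $\xi_i\mu_i=|\mu_i|$. By (4) and Markov's inequality, $\sum_i\xi_ib_i\ge S/2$ with probability at least $1/2$. Each $b_i$ is an integer, so $(b_i-\mu_i)^2\ge|b_i|/4$. Hence $\sum_i(b_i-\mu_i)^2\ge S/8$ with probability at least $1/2$.

Now average (4) over uniformly random signs. Khintchine's inequality [12] states that $|\sum_i\xi_ia_i|$ has expectation at least $(\sum_ia_i^2/2)^{1/2}$ for all reals $a_i$. Thus $8M\ge\frac12\sqrt{S/16}$, and $S\le4096M^2$. ∎

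## 6 Divide and Conquer

In this section, we first show that a narrow diagram can be assembled using only the tokens in the sets $\Pi(y)$. We then search over all such assemblies at once.

Let $K=p+2\beta(p+4)=O(\varepsilon^{-4})$. A sum $F_1+F_2$ is **local** if, for some atom $y$, both $\partial F_1$ and $\partial F_2$ are supported on $\Pi(y)$ and have $1$-norm at most $K$. A **formula** is a binary tree of fragments. Its leaves are atoms or connectors, and every other node is a local sum of its two children.

**Proposition 6.** *For every $\beta$-narrow wired diagram $Z$, there is a formula of depth $O(\beta\log n)$ whose root is $Z+N$, where $N$ is a diagram with zero flow and length $O(\beta^2\gamma\log n)\cdot\ell(Z)$.*

*Proof.* The **ports** of a set of atoms of $Z$ are the edges leaving it. Its boundary is the signed sum of their tokens. We recursively partition $Z$ into connected **pieces**. The scale of a piece $F$ is the smallest scale that is at least $\ell(F)$. We maintain two invariants, both trivial for $Z$ itself:

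1. Every piece has at most $p$ ports.
2. At the scale of its parent, the bags of its ports lie on one root-to-leaf chain.

**Pieces have a small range of heights.** Let $F$ be a piece of scale $\sigma$. The vertices and faces that its atoms touch form a connected subgraph of $R$. For each such vertex, either $F$ contains its open atom, or $F$ has a port on its rail. Their capped lengths $\min\{\ell(v),\sigma\}$ therefore sum to at most $(p+1)\sigma$. The definition of $\Pi$ now gives:

> $(\ast)$ Let $\tau$ be a token of an atom in $F$, and let $y\in F$. If, at scale $\sigma$, the bag of $\tau$ is an ancestor of the bag of a token of $y$, then $\rho_\sigma(\tau)$ is supported on $\Pi(y)$.

**Dividing a piece.** Suppose $F$ has at least two atoms. Let $\sigma$ be its scale, and let $\sigma^+$ be the scale of its parent, if it has one. The *depth* of an edge of $F$ is the depth of its token's bag at scale $\sigma$. Let $T$ be a spanning tree of $F$ of maximum total depth.

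Mark every atom of $F$ incident to a port. Mark a centroid of $T$ and its neighbours in $T$. Finally, mark the degree-three nodes of the smallest subtree $T'$ containing these marks. There are at most $2(p+4)$ marks.

Order the marks as follows. Those incident to ports come first, sorted by their deepest port at scale $\sigma^+$, from deepest to shallowest. The others follow in any order.

We maintain a partition of $T$ into subtrees, called *parts*. The *leader* of a part is its earliest mark. Initially there is one part. For each mark $y'$ after the first, let $y$ be the leader of its part, and split that part by deleting a *shallowest* edge on the $T$-path from $y$ to $y'$. In other words, we cut this path at the first separator that it meets. The final parts contain one mark each, and they are the children of $F$.

**The ports of a part are near its leader.** Call a port of a part *old* if it is a port of $F$, and *new* otherwise. We claim that, whenever a part with leader $y$ is split into $X_1\ni y$ and $X_2\ni y'$:

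- every new port of $X_1$ or $X_2$ has its image under $\rho_\sigma$ supported on $\Pi(y)$;
- every old port of $X_1$ or $X_2$ has its image under $\rho_{\sigma^+}$ supported on $\Pi(y)$;
- for the ports of $X_2$, the same holds with $y'$ in place of $y$.

For old ports, use invariant 2 and the order of the marks. If a part has old ports, then a deepest one at scale $\sigma^+$ is incident to its leader, and the others lie in ancestors of that port's bag. Apply $(\ast)$ to the parent of $F$.

For new ports, call an edge $e$ of $F$ *visible* from an atom if the $T$-paths from that atom to both ends of $e$ use only edges at least as deep as $e$. By maximality of $T$, it suffices to check one end. We show by induction that the new ports of each part are visible from its leader.

Let $e^*$ be the deleted edge, and let $e$ be a new port of $X_2$. If $e$ was already a port, then it is visible from $y$, and the $T$-path from $y$ to its end in $X_2$ contains $e^*$. Otherwise $e$ joins $X_1$ to $X_2$, and the $T$-path between its ends contains $e^*$. In both cases, $e$ is no deeper than $e^*$ and is visible from the ends of $e^*$. Since $e^*$ is shallowest between $y$ and $y'$, the edge $e$ is visible from both. The remaining new ports of $X_1$ were already visible from $y$.

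If $e$ is visible from an atom, then the locations of $e$ and of the edges leading to it form a connected subgraph of $H$. Its shallowest bag is the bag of $e$. So this bag is an ancestor of the bag of a token of that atom. The claim now follows from $(\ast)$.

**The invariants are maintained.** Let $X$ be a child with mark $y$. Its old ports are incident to $y$, so there are at most three. Every deleted edge belongs to $T'$, and $X$ contains at most one degree-three node of $T'$. Hence $T-X$ has at most three components. By narrowness, $X$ has at most $3\beta$ new ports. This proves invariant 1.

At scale $\sigma$, every port of $X$ lies in an ancestor of the bag of a token of $y$. The tokens of $y$ have equal or adjacent locations, so their bags lie on one chain. This proves invariant 2.

The centroid forms a child by itself, so each child has at most $|F|/2$ atoms. The recursion therefore has $O(\log n)$ levels.

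**Building the formula.** For each piece $F\ne Z$, we build a formula whose root is $F$ plus connectors, with boundary $\rho_{\sigma^+}(\partial F)$. For $F=Z$, the boundary will be zero.

If $F$ is a single atom, add one connector for each port. Otherwise, start with the formulas of its children, in which each port token $\tau$ appears as $\rho_\sigma(\tau)$. For each old port, add one connector to turn $\rho_\sigma(\tau)$ into $\tau$, and another to turn $\tau$ into $\rho_{\sigma^+}(\tau)$. These sums are local, by the claim and because $\tau$ is a token of the child's mark.

Now undo the splits in reverse order, adding the two fragments each time. Every part has at most $p$ old ports. Deleting it from $T$ leaves at most $2(p+4)$ components, so it has at most $2\beta(p+4)$ new ports. By the claim, these sums are also local. Each level of the recursion adds $O(\beta)$ to the depth.

The connectors occur in opposite pairs. Indeed, each connector that snaps a port is later undone, or is matched by the opposite connector at the other end of the same edge. So their sum $N$ has zero boundary and zero flow.

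For a piece of scale $\sigma$, the ports of its children use $O(\beta^2)$ connectors of scale $\sigma$, and this accounts for all connectors. The pieces on one level are disjoint, and each has scale at most $2\ell(F)+2/n$. Since $Z$ has $O(n)$ atoms and $\ell(Z)\ge1/2$, these scales sum to $O(\ell(Z))$. Lemma 3 now gives the bound on $\ell(N)$. ∎

### 6.1 Searching over Formulas

**Proposition 7.** *Given $q$, there is a deterministic algorithm running in $n(\varepsilon^{-1}\log n)^{O(\varepsilon^{-4})}$ time that either returns a vertex-cut of quotient less than $q$, or fails. It does not fail if $(1+\varepsilon)\mathrm{OPT}\le q\le4\,\mathrm{OPT}$.*

*Proof.* Choose $\gamma=\Theta(\varepsilon/(\beta^2\log n))$ so that Proposition 6 gives $\ell(N)\le\varepsilon\ell(Z)/40$. Let $D=O(\beta\log n)$ be its depth bound. Let $\eta$ be a sufficiently small constant multiple of $\varepsilon/D$.

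**The algorithm.** We store fragments in a dictionary indexed by boundary. Initially it contains all atoms and all nonempty connectors. Perform the following round $D$ times:

1. Form every local sum of two stored fragments, and discard those of length greater than $q$.
2. Group these sums into classes. Two sums share a class if their boundaries are equal, and their lengths are both zero or lie in the same interval $[(1+\eta)^a,(1+\eta)^{a+1})$ for an integer $a$.
3. In each class, choose any member $F_0$, and define the *radius* $r=\max_F\|x(F)-x(F_0)\|$ over its members $F$. Their voltages lie in an arc of length $2r$. Divide this arc into $\lceil2/\eta\rceil$ equal arcs, and add one member from each occupied arc to the dictionary.

Finally, if some stored diagram has $\ell<q\|x\|$, round it using Lemma 1(a). Otherwise, fail.

**Running time.** A sum is stored as its boundary, length and voltage, with pointers to its two summands. Positive lengths are at least $1/2$, and we may assume $q\le4nU$. Each boundary therefore starts with $O(\log(nU))$ fragments, and gains $O(\eta^{-2}\log(nU))$ per round.

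To find the local sums, enumerate at most $(2|\Pi(y)|+1)^{2K}$ pairs of boundaries for each of the $O(n)$ atoms $y$. By Lemma 4, this takes $n(\varepsilon^{-1}\log n)^{O(K)}$ time. For the rounding, propagate multiplicities backwards along the pointers. They have $O(D+\log n)$ bits, so this fits in the same bound.

**Correctness.** Suppose $(1+\varepsilon)\mathrm{OPT}\le q\le4\,\mathrm{OPT}$. Take $Z$ from Proposition 2, and put $L=\ell(Z)$. Note that $L\le q/2$. Take the formula from Proposition 6, omitting empty connectors, and let $Z'=Z+N$ be its root. Since $N$ has zero flow, only its open atoms contribute to its voltage. By (1),
$$\ell(Z')\le(1+\varepsilon/40)L,\qquad q\|x(Z')-x(Z)\|\le\varepsilon L/40.$$
We take $\eta$ small enough that $(1+\eta)^D(1+\varepsilon/40)\le1+\varepsilon/20$.

Say that a node of the formula has *rank* $t$ if its subtree has depth $t$. For each node $X$ of rank $t$, we find a fragment $\widehat X$ stored by round $t$, with
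$$\partial\widehat X=\partial X\qquad\text{and}\qquad\ell(\widehat X)\le(1+\eta)^t\ell(X).$$
For a leaf, take $\widehat X=X$. If $X=X_1+X_2$, then $\widehat X_1+\widehat X_2$ is local and has length at most $q$. It therefore belongs to a class in round $t$, of some radius $r_X$. Let $\widehat X$ be the member stored from its arc. This replacement multiplies the length by at most $1+\eta$, and changes the voltage by at most $\eta r_X$.

The radius $r_X$ is the distance between the voltages of two members $X',X''$ of the class. Both have boundary $\partial X$ and length at most $2\ell(X)$. Nodes of equal rank have disjoint sets of leaves. So we may apply Lemma 5 to $Z'$, once with the replacements $X'$ and once with the replacements $X''$. In both cases,
$$M\le3\ell(Z')/\mathrm{OPT}\le16L/q\le8.$$
Hence the radii of the nodes of one rank sum to $O(L/q)$.

The total change of voltage is thus $O(D\eta L/q)$, which is at most $\varepsilon L/(40q)$ by the choice of $\eta$. The stored diagram $\widehat{Z'}$ satisfies
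$$q\|x(\widehat{Z'})\|\ge\Big(1+\frac\varepsilon4-\frac\varepsilon{20}\Big)L>\Big(1+\frac\varepsilon{20}\Big)L\ge\ell(\widehat{Z'}),$$
so the algorithm does not fail. ∎

### 6.2 Main Theorems

Our main results follow by trying all relevant targets. We count arithmetic on $O(\log(nU/\varepsilon))$-bit numbers as constant time.

**Theorem 8.** *Let $G$ be a planar graph with $n$ vertices, integer costs in $[1,U]$, and integer weights in $[0,U]$ that are not all zero. For every $0<\varepsilon\le1$, a vertex-cut of quotient at most $(1+\varepsilon)\mathrm{OPT}$ can be found deterministically in*
$$n\log^2(nU)\,(\varepsilon^{-1}\log n)^{O(\varepsilon^{-4})}$$
*time. In particular, the running time is $2^{\mathrm{poly}(1/\varepsilon)}\,n^{1+o(1)}\log^2(nU)$.*

*Proof.* Appendix A reduces the problem to $O(\log^2(nU))$ instances with $U\le(n/\varepsilon)^{O(1)}$. On each of them, run Proposition 7 for all targets $q=2^i(1+j/\lceil1/\varepsilon\rceil)\le4nU$, where $i\ge0$ and $0\le j<\lceil1/\varepsilon\rceil$ are integers. One target lies between $(1+\varepsilon)\mathrm{OPT}$ and $(1+\varepsilon)^2\mathrm{OPT}\le4\,\mathrm{OPT}$. Return the best cut found, and rescale $\varepsilon$ by a constant. The second time bound follows from $(\log n)^a\le2^{a^2+(\log\log n)^2}$. ∎

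The **vertex expansion** of an unweighted graph is the minimum of $|N(S)\setminus S|/|S|$ over all vertex sets with $0<|S|\le n/2$, where $N(S)$ is the set of neighbours of $S$.

**Theorem 9.** *For every $0<\varepsilon\le1$, a set attaining the vertex expansion of an $n$-vertex planar graph within a factor $1+\varepsilon$ can be found deterministically in $n(\varepsilon^{-1}\log n)^{O(\varepsilon^{-4})}$ time.*

*Proof.* Use unit costs and weights. A set $S$ with $|S|\le n/2$ defines a vertex-cut with $A=S$ and $C=N(S)\setminus S$, whose denominator is at least $|S|$. So $\mathrm{OPT}$ is at most the vertex expansion. Conversely, the smaller side of a vertex-cut of quotient $r<1$ has expansion at most $r/(1-r)$.

Every planar graph has a vertex-cut with $|C|=O(\sqrt n)$ and $|A|,|B|\le2n/3$ [7]. Thus Theorem 8 returns a cut with $r=O(1/\sqrt n)$. If $n$ exceeds a sufficiently large multiple of $\varepsilon^{-2}$, its smaller side is a $(1+O(\varepsilon))$-approximation, and we rescale $\varepsilon$. For smaller $n$, try all subsets. ∎

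## A Reducing the Range of Costs and Weights

In this section, we justify the assumption $U\le(n/\varepsilon)^{O(1)}$. We use the original integer weights, and assume that $G$ is connected and $\varepsilon\le1/2$.

Let an optimal cut have cost $c^*$ and denominator $d^*$. Try all $O(\log^2(nU))$ pairs of powers of two $c_0,d_0\in[1,nU]$. One pair satisfies $c_0\le c^*<2c_0$ and $d_0\le d^*<2d_0$. With $\nu=\lceil n/\varepsilon\rceil$, define
$$c'(v)=\min\{\lceil\nu c(v)/c_0\rceil,\ 100n\nu\},\qquad w'(v)=\lfloor\nu\min\{w(v),2d_0\}/d_0\rfloor.$$
Skip any pair for which all new weights vanish.

The denominator of a cut equals $\min\{w(A\cup C),w(B\cup C)\}$. For the correct pair, the optimal cut therefore has new denominator at least $(1-\varepsilon)\nu d^*/d_0$. Its new cost is at most $(1+\varepsilon)\nu c^*/c_0$. So the new optimum is at most
$$\frac{1+\varepsilon}{1-\varepsilon}\cdot\frac{d_0}{c_0}\cdot\mathrm{OPT}\le6.$$

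The new weights sum to at most $2n\nu$, so any cut that removes a vertex of capped cost has new quotient at least $50$. A $(1+\varepsilon)$-approximate cut for the new instance thus removes no such vertex. Its original quotient is then at most $c_0/d_0$ times its new quotient, and hence at most $(1+O(\varepsilon))\mathrm{OPT}$. We return the cut with the best original quotient over all pairs.
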